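\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tO}{\tilde{O}}

\title{Near-quadratic distance sensitivity oracles\\
for multiple vertex failures via layering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an exact \textsl{distance sensitivity oracle} for any fixed number
$f$ of failed vertices and edges in an undirected graph with non-negative
weights. For $f\ge 3$ failed vertices, the smallest published exact oracle
with poly-logarithmic query time has
size\footnote{Throughout, $f$ is a constant and $\tO(\cdot)$ hides a factor
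$(\log n)^{c}$, where $c$ depends only on $f$.} $\tO(n^f)$. Our oracle has
size $\tO(n^2)$ and query time $\tO(1)$, whatever the edge weights are. Both
bounds are optimal up to poly-logarithmic factors, and both carry over to
directed acyclic graphs.
\end{abstract}

\section{Introduction}
Let $G$ be a simple undirected graph with $n$ vertices and non-negative edge
weights. An \textsl{$f$-failure distance sensitivity oracle} ($f$-DSO)
receives two vertices $s,t$ and a set $F$ of at most $f$ vertices and edges,
and returns the exact distance from $s$ to $t$ in $G-F$.

For one or two failures, an oracle costs about as much as a plain distance
table: $\tO(n^2)$ space and $\tO(1)$ query time suffice. Duan and Pettie
\cite{DP09}, who proved this for two failures, left open whether there are
such oracles for any fixed number of failures. We show that there are, in
undirected graphs and in directed acyclic graphs.

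\subsection{Existing algorithms}
For $f=1$, Demetrescu et al.\ \cite{DTCR08} obtained $O(n^2\log n)$ space and
constant query time, and Duan and Zhang \cite{DZ17} lowered the space to
$O(n^2)$. For $f=2$, the oracle of \cite{DP09} has size $O(n^2\log^3 n)$ and
query time $O(\log n)$. Building it once for each set of $f-2$ vertices
handles $f$ vertex failures in $\tO(n^f)$ space. These results hold for all
directed graphs.

Much better bounds are known when the graph is undirected and only
\emph{edges} fail. Duan and Ren \cite{DR22} achieved $O(fn^4)$ space and
$f^{O(f)}$ query time. For integer weights up to $W$, Dey and Gupta
\cite{DG24} achieved $O(f^4n^2\log^2(nW))$ space and $(f\log(nW))^{O(f^2)}$
query time. Both rely on the restoration lemma of Afek et al.\
\cite{ABKCM02}: a shortest path avoiding $f$ edges consists of at most $f+1$
shortest paths of $G$ and $f$ further edges. That lemma fails for even one
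failed vertex, as the hub of a wheel shows.

For three or more vertex failures, the smaller oracles we know of are either
approximate or take polynomial time per query. Even the
$(1+\epsilon)$-approximate oracle of Duan, Gu and Ren \cite{DGR21} has size
$n^{2+\delta}(\log n/\epsilon)^{O(f)}$, for a constant $\delta>0$.

\subsection{Our contributions}
\begin{thm}\label{main}
For every fixed $f$, every undirected graph with non-negative weights has an
exact $f$-DSO for vertex and edge failures with $\tO(n^2)$ space and $\tO(1)$
query time. Queries are deterministic, and the oracle can be built in expected
polynomial time. The same holds for directed acyclic graphs.
\end{thm}

Quadratic space is necessary even without failures. In a complete graph with
weights from $\{n,\dots,2n-1\}$ every weight is a distance, so an oracle needs
$\Omega(n^2\log n)$ bits. The theorem has two limitations. It does not cover
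directed graphs with cycles. Also, the exponent of $\log n$ comes from
Ramsey's theorem and grows very quickly with $f$.

The proof also gives a restoration lemma for vertex failures.

\begin{thm}\label{restore}
For every fixed $f$, every undirected graph $G$ with non-negative weights has
a set of $\tO(n^2)$ paths with the following property. If $|F|\le f$ and $s,t$
are connected in $G-F$, then some shortest $s$--$t$ path of $G-F$ is a
concatenation of $O(1)$ paths from the set.
\end{thm}

Our oracle stores $\tO(1)$ \emph{base paths} for each pair of vertices. A
query starts from $\{s,t\}$. In each round it inspects the base paths of all
pairs found so far, and adds the vertices that lie a power of two edges away
from a failure. The main task is to show that a constant number of rounds is
enough.

For this we consider a grid of pairs $(u_i,v_j)$ on the true shortest path
$P$, together with one layered graph that contains $P$. If the shortest paths
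of all these pairs in the layered graph meet the same failure, then many pairs
can name one common path through that failure, each with only $O(\log\log n)$
bits. We use that path to refine the layered graph. The refinement either ends
with a base path equal to $P[u_i,v_j]$, or gets stuck at a place where $P$
turns away shortly before a failure. The power-of-two steps ensure that the
query cannot keep getting stuck at the same place.

Several ingredients are borrowed. Power-of-two offsets around a failure are
from \cite{DTCR08}. Repeatedly deleting a damaged part of a candidate path is
the principle of the fault-tolerant trees of \cite{CCFK17}. We use heavy paths
\cite{ST83}, and records of a random ranking as in treaps \cite{SA96}. The
storage scheme reserves long tables for sparse sets of vertices at several
scales, a technique from \cite{BK09,DZ17}.

\subsection{Related work}
Exact oracles for many failures with polynomial query time appear in
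\cite{WY13,BS19,KS23}. Long \cite{Long26} gave vertex-failure oracles with
stretch $O(k^6)$ and size $\tO(n^{1+1/k})$, with polynomial dependence on $f$.
Harada and Terao \cite{HT26} compute all replacement distances under $f\ge2$
edge failures in a directed graph in $O(n^{f+2})$ time.

\section{Preliminaries}
The graph is undirected until the end of Section~\ref{oracle}. All constants
may depend on $f$.

\begin{itemize}
\item We use a RAM with $\Omega(\log n)$-bit words. A length occupies $O(1)$
words, and lengths can be added, subtracted and compared in constant time.

\item We subdivide every edge by a \emph{midpoint}, giving each half of the
edge half of its weight. From now on $G$ is the subdivided graph, and all
failures are vertices. The $n$ original vertices are \emph{terminals}. Thus
$G$ has $O(n^2)$ vertices, and a path has at most $2n$ edges.

\item We add to the edge weights distinct positive infinitesimals
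$\epsilon_1\gg\epsilon_2\gg\cdots$. Then every subgraph has at most one
shortest walk between two given vertices, and that walk is a path. The
infinitesimals are used only in preprocessing and in the analysis.

\item Paths are simple and oriented. We write $|Q|$ for the number of edges of
$Q$, and $Q[x,y]$ for its subpath from $x$ to $y$. A subpath of $Q$ always has
the orientation of $Q$.

\item A \emph{replacement path} is a shortest path in $G-D$ for some vertex
set $D$ with $|D|\le f$. There are $n^{O(f)}$ replacement paths, and their
subpaths are again replacement paths.
\end{itemize}

We use two forms of Ramsey's theorem \cite{GRS90}. For a fixed number of
colors and any $k$, every coloring of the cells of a large enough square grid
has a monochromatic $k\times k$ subgrid. Likewise, every coloring of the
$4$-subsets of a large enough set is constant on the $4$-subsets of some $k$
elements.

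The next lemma is where we need the graph to be undirected.

\begin{lem}\label{meet}
Let $A$ and $B$ be shortest paths in induced subgraphs $H_A$ and $H_B$, with
$A\subseteq H_B$ and $B\subseteq H_A$. If they meet, then their common
vertices form a subpath of $A$, which is also a subpath of $B$ or of its
reverse.
\end{lem}
\begin{proof}
Let $p,q$ be the first and last vertices of $A$ that lie on $B$. The parts of
$A$ and $B$ between $p$ and $q$ are both shortest in $H_A\cap H_B$, so they
coincide.
\end{proof}

\begin{cor}\label{corners}
Two replacement paths $Q,Q'$ have at most $2(f+1)^2$ common vertices whose
sets of neighbors on $Q$ and on $Q'$ differ.
\end{cor}
\begin{proof}
Let $Q,Q'$ be shortest in $G-D$ and $G-D'$. Each of $Q-D'$ and $Q'-D$ has at
most $f+1$ components. Apply Lemma~\ref{meet} to every pair of components.
This covers the common vertices by at most $(f+1)^2$ common subpaths, and only
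the ends of these can have different neighbors.
\end{proof}

\section{Layered graphs and the common candidate lemma}\label{layers}

\begin{defn}
A \emph{track} is an oriented path of $G$ with a distinguished vertex, its
\emph{center}. A \emph{layer} is either an induced subgraph of $G$ (a
\emph{plain layer}) or a union of vertex-disjoint tracks (a \emph{track
layer}).

A \emph{layered graph} $\cL=(H_1,\dots,H_h)$ is a directed graph with a node
$(x,a)$ for each vertex $x$ of each layer $H_a$. Edges of a plain layer give
arcs in both directions. Edges of a track give arcs in the direction of the
track only. There is also an arc from $(x,a)$ to $(x',a+1)$ whenever both
nodes exist and $xx'$ is an edge of $G$.
\end{defn}

All our layered graphs have $O(1)$ layers. Arcs inherit their lengths from
$G$. We break the remaining ties by giving each arc its own, still smaller,
infinitesimal. Write $\pi(x,y)$ for the unique shortest path between two
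nodes. For terminals $u,v$, put $\Pi_\cL(u,v)=\pi((u,1),(v,h))$, if this path
exists. Forgetting the layers \emph{projects} it to a walk in $G$.

For each $\cL$ we fix the following, independently of any pair $(u,v)$.
\begin{enumerate}[(i)]
\item For each node $x$, heavy path decompositions \cite{ST83} of the tree
$T_x$ of shortest paths from $x$ and of the tree $\widehat T_x$ of shortest
paths to $x$. The heavy paths partition the nodes of the tree, and the path
between the root and any node meets $O(\log n)$ of them. We orient heavy paths
as in $\cL$.
\item A ranking of the nodes. A \emph{record} of a sequence is a node that
outranks all earlier ones. We require that every shortest path of $\cL$, read
in either direction, has $O(\log n)$ records.
\end{enumerate}
A random ranking satisfies (ii) with probability at least $1/2$. Indeed, the
$i$-th node of a fixed sequence is a record with probability $1/i$,
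independently for different $i$. A Chernoff bound and a union bound over the
$O(n^4)$ shortest paths give the claim.

\begin{defn}
Let $\Pi=\Pi_\cL(u,v)$ and $\hat v=(v,h)$. For each heavy path $C$ of
$\widehat T_{\hat v}$ that meets $\Pi$, let $m$ be the first node of $\Pi$ on
$C$. Consider the three sequences that start at $m$ and go forward along
$\Pi$, backward along $\Pi$, and backward along $C$. Their records are the
\emph{anchors} of $(u,v)$.

For each anchor $c$, take each heavy path of $T_c$ that meets $\pi(c,\hat v)$.
Its part in layer $a$, if nonempty, is a \emph{candidate} of $(u,v)$ in
layer~$a$.
\end{defn}

A pair has $O(\log^2 n)$ anchors and $O(\log^3n)$ candidates. We regard a
candidate in layer $a$ as a path of $H_a$; it is a shortest path there.

\begin{lem}[Common candidate]\label{common}
Let $u_i,v_j$, for $1\le i,j\le k^2+k$, be terminals, not necessarily
distinct. Suppose that every path $\Pi_{ij}=\Pi_\cL(u_i,v_j)$ contains the
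node $y$. Then there are $k$ rows $i$ and $k$ columns $j$ whose $k^2$ pairs
$(u_i,v_j)$ have a common candidate containing $y$.
\end{lem}
\begin{proof}
Let $R_i=\pi((u_i,1),y)$, which is a prefix of $\Pi_{ij}$ for every $j$. Take
the heavy path of $\widehat T_{\hat v_j}$ through $y$, and let $C_j$ be its
prefix ending at $y$. Let $m_{ij}$ be the first node of $\Pi_{ij}$ on this
heavy path. Then $O_{ij}=\pi(m_{ij},y)$ is a suffix of both $R_i$ and $C_j$.
Let $c_{ij}$ be the node of highest rank on $O_{ij}$.

Select the cells $(i,j)$ one at a time, in non-increasing order of the rank of
$c_{ij}$. Stop as soon as some row or column has $k$ selected cells. Let
$(i_0,j_0)$ be the last selected cell, and put $c=c_{i_0j_0}$. Note that $c$
outranks all other nodes of $\pi(c,y)$. There are two cases.

\begin{enumerate}[(1)]
\item Column $j_0$ has $k$ selected cells. Keep their rows. For a kept row
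$i$, both $O_{ij_0}$ and $O_{i_0j_0}$ are suffixes of $C_{j_0}$. If $O_{ij_0}$
missed $c$, all its nodes would rank below $c$, and $(i,j_0)$ would not have
been selected. Hence $c\in R_i$. The kept rows contain at most $k^2$ selected
cells, so we can keep $k$ columns that avoid all of these cells.
\item Row $i_0$ has $k$ selected cells. Keep their columns. The same argument
with suffixes of $R_{i_0}$ gives $c\in C_j$ for every kept column $j$. Keep
$k$ rows that have no selected cell in these columns.
\end{enumerate}

In both cases each kept cell $(i,j)$ is unselected, and $c$ lies on $R_i$ or
on $C_j$. In particular $\pi(c,\hat v_j)$ contains $y$.

If $c\in O_{ij}$, then $c=c_{ij}$, because $c_{ij}$ does not outrank $c$. So
$c$ is a record going forward from $m_{ij}$. Otherwise $c$ precedes $m_{ij}$
on $R_i$ or on $C_j$, and it is a record going backward from $m_{ij}$ along
that path. Thus $c$ is an anchor of every kept pair. The heavy path of $T_c$
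through $y$ gives the common candidate.
\end{proof}

\section{Base paths}\label{base}

\subsection{Construction}
We first describe how to cut a path $J$ into tracks. Choose an orientation of
$J$ and number its vertices $0,1,2,\dots$ in that order. Choose $r\ge 0$ with
$2^r\le |J|+1$, and choose $\rho\in\{0,\dots,7\}$. Every vertex whose number
is congruent to $\rho2^r$ modulo $2^{r+3}$ becomes a center. Its track is the
part of $J$ within $2^{r+1}$ edges of it. These tracks are disjoint, and we
say that the resulting layer is \emph{cut from $J$}. There are $O(\log n)$
such layers.

\begin{lem}\label{cut}
Every subpath $R$ of $J$ or of its reverse is a subpath of some track, in a
layer cut from $J$, whose center lies on $R$.
\end{lem}
\begin{proof}
Orient $J$ like $R$, and choose $r$ with $2^r\le |R|+1<2^{r+1}$. Some vertex
of $R$ has a number divisible by $2^r$. Choose $\rho$ to make it a center.
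\end{proof}

Put $\phi_0=0$, $\phi_i=(f+2)\phi_{i-1}+(f+1)f+1$, and $\Lambda=\phi_f$. Fix
distinct terminals $u,v$. For each \emph{level} $\ell=0,\dots,\Lambda$ we
define a family $\fL_\ell(u,v)$ of layered graphs and a set $\cB_\ell(u,v)$ of
replacement paths. The only member of $\fL_0(u,v)$ consists of the single
plain layer $G$. In what follows, $\cL$ ranges over the members of
$\fL_\ell(u,v)$ in which $\Pi=\Pi_\cL(u,v)$ exists.

\paragraph{Paths.}
For a track $Z$, let $Z^+$ be its longest subpath that starts at the center
and is a replacement path. Let $Z^-$ be its longest subpath that ends at the
center and is a replacement path. For each $\cL$, put into $\cB_\ell(u,v)$:
\begin{enumerate}[(i)]
\item the projection of $\Pi$, if it is a replacement path;
\item the paths $Z^+$ and $Z^-$, for each track $Z$ of $\cL$ that $\Pi$ visits.
\end{enumerate}
Note that $\Pi$ visits exactly one track in each track layer.

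\paragraph{Marks.}
A vertex $x$ of $Q\in\cB_\ell(u,v)$ is a \emph{corner} of $Q$ if $x$ is an end
of $Q$, or $x\in\{u,v\}$, or $x$ lies on some $Q'\in\cB_\ell(u,v)$ and has
different sets of neighbors on $Q$ and $Q'$. The \emph{marks} of $Q$ are its
corners and the vertices that lie $2^r$ edges from a corner along $Q$, for
some $r\ge0$. Corners and marks depend on $u$, $v$ and $\ell$.

\paragraph{Refinements.}
The family $\fL_{\ell+1}(u,v)$ consists of all layered graphs obtained from
some $\cL$ by one of three operations.
\begin{description}
\item[Split.] Take a plain layer $H_a$ and a candidate $J$ of $(u,v)$ in it.
Replace $H_a$ by a sequence of at most $2f+3$ layers, each of which is either
$H_a-V(J)$ or a layer cut from $J$. Then discard any number of layers from the
two ends of the layered graph, leaving at least one.
\item[Remove.] Delete from its layer a track that $\Pi$ visits.
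\item[Trim.] Take a track $Z$ that $\Pi$ visits, and number its vertices after
the center $1,2,\dots$. Let $p$ be the number of a mark of $Z^+$, or let
$p=|Z^+|+1$. Round $p$ up or down to a positive multiple $\tau$ of some
$2^r\le 2n$. Delete the vertices of $Z$ numbered $\tau$ or more. The mirror
operation, which uses $Z^-$ and deletes a prefix of $Z$, is also allowed.
\end{description}

The \emph{base paths} of $(u,v)$ are the members of
$\cB(u,v)=\bigcup_{\ell\le\Lambda}\cB_\ell(u,v)$.

\begin{lem}\label{size}
$|\cB(u,v)|=\tO(1)$.
\end{lem}
\begin{proof}
Each layered graph has at most $1+(2f+2)\Lambda$ layers. Hence
$|\cB_\ell|=O(|\fL_\ell|)$. By Corollary~\ref{corners}, a path of $\cB_\ell$
has $O(|\fL_\ell|\log n)$ marks. So each $\cL$ admits $\tO(1)$ splits, $O(1)$
removals and $O(|\fL_\ell|\log^2n)$ trims. Therefore
$|\fL_{\ell+1}|=\tO(|\fL_\ell|^2)$, and $\Lambda$ is a constant.
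\end{proof}

\subsection{Gaps}
For the rest of this section, fix a set $F$ of at most $f$ failures and a
shortest path $P$ of $G-F$. Let $u,v$ be terminals on $P$, with $u$ strictly
before $v$. The pair $(u,v)$ is \emph{resolved} if $P[u,v]\in\cB(u,v)$.

\begin{defn}
Let $Q\in\cB_\ell(u,v)$ start at a vertex of $P$, and let $y\in F$ lie on $Q$.
Let $b$ be the end of the longest prefix of $Q$ that is a subpath of $P$.
Suppose that $b\in P[u,v]$, and that no vertex of $Q[b,y]$ other than $b$ is a
mark of $Q$. Then the path $Q[b,y]$ is a \emph{forward gap} of $(u,v)$ at
level $\ell$, and $b$ is its \emph{foot}.

A \emph{backward gap} $Q[y,b]$ is the mirror image: $Q$ ends on $P$, and the
foot $b$ is the start of the longest suffix of $Q$ that is a subpath of $P$.
\end{defn}

Two pairs \emph{share} a gap if the same path is a gap of both, at the same
level and in the same direction. The base paths $Q$ that witness this may
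differ.

\begin{lem}\label{few}
A pair has at most $4f(\Lambda+1)$ gaps.
\end{lem}
\begin{proof}
By symmetry, it suffices to show that at most two forward gaps of a given
level end at a given failure $y$. Let $\gamma=Q[b,y]$ be one. No vertex of
$\gamma$ after $b$ is a corner of $Q$. So every path of $\cB_\ell(u,v)$
through such a vertex has the same two neighbors there as $Q$. In particular,
a gap can enter $y$ by only two edges.

Let $\gamma'=Q'[b',y]$ enter by the same edge as $\gamma$. Walking backward
from $y$, we see that $\gamma$ is a subpath of $Q'$, and likewise that
$\gamma'$ is a subpath of $Q$. Suppose that $b$ is strictly before $b'$. Then
the first edge of $\gamma$ lies in the prefix of $Q'$ ending at $b'$, so $P$
traverses it in the same direction. This contradicts the choice of $b$.
Exchanging the roles, $b'$ is not strictly before $b$ either. Hence
$\gamma=\gamma'$.
\end{proof}

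\subsection{The shared gap lemma}

\begin{lem}\label{grid}
There is a constant $K_0$ with the following property. Let $u_1,\dots,u_{K_0}$
and $v_1,\dots,v_{K_0}$ be terminals on $P$, possibly with repetitions, such
that every $u_i$ is strictly before every $v_j$. If no pair $(u_i,v_j)$ is
resolved, then $(u_i,v_j)$ and $(u_{i'},v_{j'})$ share a gap for some $i<i'$
and $j<j'$.
\end{lem}
\begin{proof}
A layer containing $i$ failures has \emph{potential} $\phi_i$ if it is plain,
and potential $i$ if it is a track layer. The potential of a layered graph is
the sum over its layers.

We proceed in rounds $\ell=0,1,\dots$, maintaining a subgrid of the pairs
$(u_i,v_j)$ and one layered graph $\cL=(H_1,\dots,H_h)$. The invariants are as
follows.
\begin{enumerate}[(a)]
\item $\cL\in\fL_\ell(u_i,v_j)$ for every remaining pair.
\item Some subpath of $P$ can be cut, by deleting $h-1$ edges, into
consecutive nonempty pieces $P_1,\dots,P_h$, where $P_a$ is a path of $H_a$.
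If $H_a$ is a track layer, then $P_a$ is a subpath of a track and contains its
center. All remaining $u_i$ lie on $P_1$, and all remaining $v_j$ lie on $P_h$.
\item The potential of $\cL$ is at most $\Lambda-\ell$.
\end{enumerate}
They hold for $\ell=0$ with $P_1=P$.

Each round passes to a subgrid a bounded number of times. It does so by
Lemma~\ref{common}, or by the pigeonhole principle or Ramsey's theorem with a
bounded number of colors. Each such step leaves a grid of any prescribed
constant size, provided that the previous size is a large enough constant. By
(c) the number of rounds is bounded. So we can choose $K_0$ such that at least
two rows and two columns always remain.

Consider round $\ell$. By (b), each path $\Pi_{ij}=\Pi_\cL(u_i,v_j)$ exists,
and its projection is no longer than $P[u_i,v_j]$. If the projection avoided
$F$, it would equal $P[u_i,v_j]$, and the pair would be resolved by (a). So
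every $\Pi_{ij}$ contains a failure. In particular the potential is positive,
and $\ell<\Lambda$. By Ramsey's theorem, we pass to a subgrid in which all
$\Pi_{ij}$ contain the same node $(y,a)$ with $y\in F$. There are four cases.

\begin{enumerate}[(1)]
\item \emph{$H_a$ is plain.}

By Lemma~\ref{common}, pass to a subgrid with a common candidate $J$ in layer
$a$ that contains $y$. Each of the at most $f+1$ components of $J-F$ is
shortest in $H_a$ and lies in $G-F$. The piece $P_a$ is shortest in $G-F$ and
lies in $H_a$. By Lemma~\ref{meet}, $P_a$ meets each component in at most one
common subpath.

Hence $P_a$ can be cut at edges into at most $f+1$ pieces that run along $J$
and at most $f+2$ pieces that avoid $J$. Give each piece of the first kind its
layer from Lemma~\ref{cut}. Give each piece of the second kind the layer
$H_a-V(J)$. If $H_a$ contains $g$ failures, then $H_a-V(J)$ contains at most
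$g-1$, since $y\in J$. So the new layers have total potential at most
\[(f+2)\phi_{g-1}+(f+1)f=\phi_g-1.\]

By the pigeonhole principle, keep rows whose $u_i$ lie in one piece, and
columns whose $v_j$ lie in one piece. The former piece is not after the
latter. Discard the layers before the former and after the latter. Altogether
this is a Split that is available to every remaining pair.

\item \emph{$H_a$ is a track layer, and its track $Z$ through $y$ does not
contain $P_a$.}

Every $\Pi_{ij}$ visits $Z$. Remove it. This keeps (b) and lowers the
potential.

\item \emph{$Z$ contains $P_a$, and $y$ comes after $P_a$ on $Z$.}

Here $a<h$. Otherwise $\Pi_{ij}$ would have to go from $y$ along $Z$ to
$v_j\in P_a$, against the orientation of $Z$.

Number the vertices of $Z$ from its center, which has number $0$. Let $e$ be
the last vertex of $P_a$. Let $I$ be the interval of numbers of the vertices
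after $e$, up to and including $y$. The part of $Z$ from the center to $e$ is
a subpath of $P$, so $Z^+$ contains it.

Call a pair \emph{good} if $I$ contains one of the values $p$ that the pair
may use to Trim $Z$. By Ramsey's theorem, we may assume that all remaining
pairs are good or that none is.

Suppose that all are good. Let $2^r$ be the largest power of two with a
multiple $\tau$ in $I$. This multiple is unique, because one of any two
consecutive multiples of $2^r$ is divisible by $2^{r+1}$. So every $p\in I$
rounds up or down to $\tau$, and all pairs can perform the same Trim. It
deletes $y$ and keeps $P_a$.

Suppose that none is good. Then $y\in Z^+$, since otherwise $|Z^+|+1\in I$.
Moreover, for each pair, $I$ contains no mark of $Z^+$. Let $b$ be the end of
the longest prefix of $Z^+$ that is a subpath of $P$. Then $b$ is at or after
$e$, and strictly before $y$. On $P$, every $u_i$ is at or before $e$. Every
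$v_j$ is strictly after $e$, because $a<h$. If some $v_j$ were at or before
$b$, it would be a corner of $Z^+$ with its number in $I$. Hence
$b\in P[u_i,v_j]$ for all remaining pairs. They all share the forward gap
$Z[b,y]$, and the lemma follows.

\item \emph{$Z$ contains $P_a$, and $y$ comes before $P_a$ on $Z$.}

This is the mirror image of (3). We have $a>1$, since a path that starts at
$u_i\in P_a$ cannot reach $y$ along $Z$. Using $Z^-$, we obtain a common Trim
or a shared backward gap.
\end{enumerate}

Thus every round either finds a shared gap or establishes (a)--(c) for
$\ell+1$. The latter cannot go on forever, since we showed that the invariants
force $\ell<\Lambda$.
\end{proof}

In Lemma~\ref{grid} all rows come before all columns. Our applications need a
gap that is shared by an early pair and a late pair.

\begin{lem}[Shared gap]\label{shared}
There is a constant $K$ with the following property. Let $u_1,\dots,u_K$ and
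$v_1,\dots,v_K$ be terminals on $P$. Suppose that for all $i<j$, the vertex
$u_i$ is strictly before $v_j$ and $(u_i,v_j)$ is not resolved. Then
$(u_i,v_j)$ and $(u_{i'},v_{j'})$ share a gap for some $i<j<i'<j'$.
\end{lem}
\begin{proof}
List the gaps of $(u_i,v_j)$, with their levels and directions, as
$\gamma_1(i,j),\gamma_2(i,j),\dots$. Color each set of four indices $a<b<c<d$
by
\[\{(\alpha,\beta):\gamma_\alpha(a,c)=\gamma_\beta(b,d)\}.\]
By Lemma~\ref{few} the number of colors is bounded. So for large $K$ there are
$\max\{6,2K_0\}$ indices all of whose $4$-subsets have the same color. Rename
them $1,2,\dots$ in increasing order.

Apply Lemma~\ref{grid} with the first $K_0$ indices as rows and the next $K_0$
as columns. It shows that the common color contains some $(\alpha,\beta)$. The
sets $\{1,2,3,6\}$, $\{1,2,5,6\}$ and $\{1,4,5,6\}$ now give
\[\gamma_\alpha(1,3)=\gamma_\beta(2,6)=\gamma_\alpha(1,5)=\gamma_\beta(4,6).\]
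Take $(i,j,i',j')=(1,3,4,6)$.
\end{proof}

\section{Storing long paths}\label{store}
There are $\tO(n^2)$ base paths, but each may have $\Omega(n)$ edges. In this
section we represent them compactly.

\subsection{A restoration lemma}
\begin{lem}\label{pieces}
Let $S$ be a set of terminals. Every replacement path $P$ is a concatenation
of fewer than $K$ paths from $\bigcup_{u,v\in S}\cB(u,v)$ and at most $K$
paths with no interior vertex in $S$.
\end{lem}
\begin{proof}
We may assume that $P$ meets $S$. Let $p_1$ be its first vertex in $S$. Given
$p_i$, let $q_i$ be the last vertex of $P$ in $S$ such that $(p_i,q_i)$ is
resolved; put $q_i=p_i$ if there is none. Let $p_{i+1}$ be the next vertex of
$P$ in $S$ after $q_i$, and stop if there is none.

No pair $(p_i,p_j)$ with $i<j$ is resolved. Suppose that $p_K$ exists.
Lemma~\ref{shared}, with $u_i=v_i=p_i$, gives a gap whose foot lies on both
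$P[p_i,p_j]$ and $P[p_{i'},p_{j'}]$, where $j<i'$. This is impossible, as
these subpaths are disjoint. So there are fewer than $K$ paths $P[p_i,q_i]$.
The at most $K$ remaining parts of $P$ have no interior vertex in $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{restore}]
Take the original edges together with all base paths whose ends are terminals.
Apply Lemma~\ref{size}, and Lemma~\ref{pieces} with $S$ the set of all
terminals.
\end{proof}

\subsection{Data structure}
Put $L_k=2^{2^k}$. For each $k\ge1$ with $L_k<2n$, choose a set $S_k$ of
terminals that meets the interior of every replacement path with more than
$L_k$ edges. There are $n^{O(f)}$ such paths, and each has at least $L_k/2$
interior terminals. So the greedy hitting set has size $O((n/L_k)\log n)$.

The \emph{dictionary} consists of:
\begin{enumerate}[(i)]
\item every vertex of $G$, and every edge in both orientations;
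\item for each $k$ and all distinct $u,v\in S_k$, the paths of $\cB(u,v)$ with
at most $L_{k+1}=L_k^2$ edges.
\end{enumerate}
Each dictionary path is stored as an array of vertices and prefix lengths,
together with a search tree that maps each of its vertices to its position.

\begin{lem}\label{dict}
The dictionary occupies $\tO(n^2)$ space. Given the dictionary, any
replacement path $Q$ can be represented in $\tO(1)$ further words so that the
following take $\tO(1)$ time: testing whether a vertex is on $Q$ and finding
its position, finding the vertex at a given position, and computing the length
of a subpath.
\end{lem}
\begin{proof}
Part (i) takes $O(n^2)$ space. By Lemma~\ref{size}, each of the
$O(\log\log n)$ values of $k$ contributes
$|S_k|^2\cdot L_k^2\cdot\tO(1)=\tO(n^2)$.

We claim that a replacement path with at most $L_k$ edges is a concatenation
of at most $4(2K)^{k-1}$ dictionary paths. For $k=1$ use single edges. For a
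path with at most $L_{k+1}$ edges, apply Lemma~\ref{pieces} with $S_k$. The
fewer than $K$ base paths obtained have at most $L_{k+1}$ edges, so they are
in the dictionary. The at most $K$ other parts are replacement paths with no
interior vertex in $S_k$, so each has at most $L_k$ edges. The claim follows
by induction.

The least $k$ with $L_k\ge2n$ is $\log_2\log_2n+O(1)$. Hence every replacement
path is a concatenation of $\tO(1)$ dictionary paths. Represent it by a list
of pointers to them. Each operation scans this list.
\end{proof}

\section{The oracle}\label{oracle}

\subsection{Data structure}
We store:
\begin{enumerate}[(i)]
\item the weighted adjacency matrix of the original graph, and the two
neighbors of each midpoint;
\item the dictionary;
\item for all distinct terminals $u,v$, the paths of $\cB(u,v)$, represented
as in Lemma~\ref{dict}.
\end{enumerate}
By Lemmas~\ref{size} and~\ref{dict}, the space is $\tO(n^2)$. Layered graphs
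and marks are not stored.

\subsection{Query algorithm}
Let $(s,t,F)$ be a query. We may assume that $s\ne t$ and $s,t\notin F$.

\begin{enumerate}[(1)]
\item Put $X_1=\{s,t\}$.
\item For $k=1,\dots,K-1$, form $X_{k+1}\supseteq X_k$ as follows. Go through
all distinct $u,v\in X_k$, all $Q\in\cB(u,v)$, all $y\in F$ on $Q$, and all
$r\ge0$ with $2^r\le4n$. Take the vertices $2^r$ edges before and $2^r$ edges
after $y$ on $Q$, stopping at the end of $Q$ if it is reached first. Add each
of them that is a terminal. For each that is a midpoint, add its two
neighbors.
\item Build a weighted graph $A$ on $X_K$. It contains the surviving original
edges between vertices of $X_K$. In addition, for all distinct $u,v\in X_K$
and all $Q\in\cB(u,v)$, each subpath of $Q$ that avoids $F$ and has both ends
in $X_K$ gives an edge of $A$ of the same length.
\item Return the distance from $s$ to $t$ in $A$.
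\end{enumerate}

We have $|X_{k+1}|=\tO(|X_k|^2)$, and $K$ is a constant. So the query takes
$\tO(1)$ time.

\begin{lem}
The query returns the distance from $s$ to $t$ in $G-F$.
\end{lem}
\begin{proof}
Every edge of $A$ stands for a path of $G-F$, so the answer is never too
small. Suppose that $s$ and $t$ are connected in $G-F$, and let $P$ be the
shortest path between them. Let $x,x'$ be consecutive members of $X_K$ along
$P$. It suffices to show that $P[x,x']$ gives an edge of $A$. This is clear if
$P[x,x']$ is a single original edge, so assume that it is not.

Fix a midpoint $z$ on $P[x,x']$. Let $u_k$ be the last member of $X_k$ before
$z$ on $P$, and let $v_k$ be the first one after $z$. Every $P[u_i,v_j]$
contains $P[x,x']$. So we are done if some pair $(u_i,v_j)$ is resolved.

Otherwise Lemma~\ref{shared} gives $i<j<i'<j'$ and a gap $\gamma$ shared by
$(u_i,v_j)$ and $(u,v)=(u_{i'},v_{j'})$. We derive a contradiction when
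$\gamma$ is a forward gap; the backward case is its mirror image. Let $\gamma$
run from its foot $b$ to the failure $y$, and put $g=|\gamma|\ge1$. Let $Q$
and $Q'$ be the base paths that witness the gap for $(u_i,v_j)$ and $(u,v)$,
respectively.

Choose $r$ with $g\le2^r<2g$. Let $w$ be the vertex $2^r$ edges before $y$ on
$Q$, or the start of $Q$ if that is nearer. The prefix of $Q$ up to $b$ is a
subpath of $P$. So $w$ lies on $P$, at or before $b$, and fewer than $g$ edges
from $b$. Since $u_i,v_j\in X_j$, step (2) puts $w$ or both its neighbors into
$X_{j+1}\subseteq X_{i'}\subseteq X_{j'}$. In particular $w\ne z$, because
$P[x,x']$ is not a single original edge.

We claim that $Q'$ has a corner $d$ edges before $b$, for some $0\le d<g$.
\begin{enumerate}[(a)]
\item Suppose that $w$ is before $z$. Then $u$ is at or after $w$. It is also
at or before the foot $b$, so it is fewer than $g$ edges before $b$. The
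prefix of $Q'$ up to $b$ is a subpath of $P$. Either it contains $u$, which is
then a corner, or it starts after $u$, and its start is a corner.
\item Suppose that $w$ is after $z$. Then $v$ is at or before $w$, and hence
at or before $b$. As $b\in P[u,v]$, we get $b=v$. So $b$ itself is a corner.
\end{enumerate}

The interval $(d,d+g]$ contains a power of two: it contains $1$ if $d=0$, and
it contains $(d,2d]$ otherwise. So some vertex of $\gamma$ other than $b$ is a
mark of $Q'$. This contradicts the definition of a gap.
\end{proof}

Together with the appendix, this proves Theorem~\ref{main} for undirected
graphs.

\paragraph{Acyclic graphs.}
We use a standard reweighting. Number the vertices $1,\dots,n$ in topological
order, and let $M$ exceed the sum of all weights. Replace each arc $(i,j)$ of
weight $\omega$ by an undirected edge of weight $\omega+M(j-i)$. A path from
$s$ to $t$ that follows the arcs now has length $M(t-s)$ plus its original
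length, which is less than $M$. A path that uses some arc backward has length
at least $M(t-s)+2M$. So under any failures, the undirected distance
determines whether $t$ is reachable from $s$, and at what distance.

\section{Concluding remarks}
The oracle can also report a shortest path, in $\tO(1)$ time plus time linear
in the number of its edges. Each edge of $A$ is an original edge or a
concatenation of $\tO(1)$ segments of dictionary arrays.

Two questions remain. The first is whether Theorem~\ref{main} holds for all
directed graphs. There, two shortest paths can meet many times in opposite
orders, so Lemma~\ref{meet} fails and a Split may need unboundedly many
layers. The second is whether $O(n^2)$ space and constant query time are
possible for every fixed $f$, as they are for $f=1$.

\appendix
\section{Preprocessing algorithm}
A length with infinitesimals is a vector of polynomially many numbers,
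compared lexicographically. We list all replacement paths by running
Dijkstra's algorithm from every vertex in every graph $G-D$ with $|D|\le f$.
This takes $n^{O(f)}$ time.

Next we generate the families $\fL_\ell(u,v)$ level by level. There are
$\tO(n^2)$ layered graphs in total, each with $O(n^2)$ nodes. We keep them in
one table, so that all pairs use the same tie-breaking, heavy paths and
ranking for a given layered graph. When a layered graph first appears, we draw
random rankings until one satisfies condition (ii) of Section~\ref{layers}.
The condition can be checked in polynomial time, and at most two draws are
needed in expectation. This is the only use of randomness, and it does not
affect the correctness, size or query time of the oracle.

Candidates, base paths, marks and refinements are computed directly from their
definitions, using the list of replacement paths. The same list yields the
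greedy hitting sets $S_k$. Finally, the proofs of Lemmas~\ref{pieces}
and~\ref{dict} are greedy procedures that produce the pointer lists. For fixed
$f$, the total expected time is polynomial.

\end{document}
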